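\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\dD}{\mathcal{D}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\pP}{\mathcal{P}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\tT}{\mathcal{T}}
\newcommand{\uU}{\mathcal{U}}
\newcommand{\vV}{\mathcal{V}}
\newcommand{\Dlz}{\mathcal{D}^{\le0}}
\newcommand{\Dgo}{\mathcal{D}^{\ge1}}
\newcommand{\f}{\varphi}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\NS}{NS}

\newtheorem{LEM}{Lemma}
\newtheorem{REM}[LEM]{Remark}
\newtheorem{THM}[LEM]{Theorem}
\newtheorem{PROP}[LEM]{Proposition}
\newenvironment{ITEM}[1]{\begin{trivlist}\item[\hspace{\labelsep}{\bf#1}]}{\end{trivlist}}
\newenvironment{PROOF}{\par\noindent{\bf Proof.}}{\hfill$\Box$\par\medskip}

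\begin{document}

\title{Lattices of $t$-structures and stability conditions\\ in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction.}

Take two $t$-structures in a triangulated category. Truncate an object with respect to the first one, then the second one, then the first one again, and so on. Does the process stop? If it always does, the intersection of the two aisles $\Dlz$ is the aisle of a new $t$-structure. In a category with infinite sums one can make up for an infinite process by passing to a limit. The bounded derived category of coherent sheaves has no such limits.

Bondal \cite{Bo} showed that the intersection of two aisles in $\dD^b(\pp^2)$ need not be an aisle. He found conditions under which the process stops after two steps, and used them to construct perverse coherent sheaves. His paper raises two problems. One is to find a large class of $t$-structures which is a lattice. The other is to compare the lattice operations with Bridgeland's stability conditions, the other main source of $t$-structures. Here we solve both problems for abelian surfaces and for the K3 category of a very general cubic fourfold. The answer to the first problem is the largest possible one: {\em all} $t$-structures in these categories form a complete lattice, and every intersection of aisles is an aisle.

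Few lattices of this kind were known. Broomhead, Pauksztello and Ploog \cite{BPP} studied an iterated truncation and determined when it produces a $t$-structure for tame hereditary algebras. Gratz and Zvonareva \cite{GZ} proved that the $t$-structures in a discrete cluster category of type $A$ form a lattice, by listing them. For projective varieties, the set of all $t$-structures has been described, as far as we know, only in dimension one \cite{GKR}, \cite{SvR}.

Our existence theorem needs no list. It applies to any $2$-Calabi--Yau category, in particular to any K3 surface, and says that the only obstruction comes from {\em rigid} objects, those with $\Ext^1(E,E)=0$. The $t$-structures whose aisles contain the same rigid objects form a complete lattice (theorem \ref{lattice}). This lattice is completely semidistributive (theorem \ref{semidis}), though in general not modular. The finiteness behind the theorem is an inequality of Mukai \cite{Mu3}. Huybrechts, Macr\`\i\ and Stellari \cite{HMS} used it to bound the number of Harder--Narasimhan factors of an object and to prove stability of semirigid objects. We use it to construct truncation functors. The condition on rigid objects cannot be dropped. On a projective Kummer surface we give two $t$-structures, both with heart equivalent to the category of coherent sheaves, which have no greatest lower bound at all (theorem \ref{kummer}).

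Then we turn to stability conditions. Let $X$ be a complex abelian surface, and fix any one of Bridgeland's stability conditions $(Z,\pP)$ on it. We prove that {\em every non-trivial $t$-structure in $\dD^b(X)$ is bounded and is obtained by a single tilt from one of the hearts $\pP(\f,\f+1]$, $\pP[\f,\f+1)$} (theorem \ref{tilt}). No finiteness or numerical assumption is made on the $t$-structure. The same holds for a very general cubic fourfold (theorem \ref{cubic}). This is a two-dimensional analogue of the theorem of Gorodentsev, Kuleshov and Rudakov on elliptic curves \cite{GKR}.

The proof attaches to a $t$-structure a $1$-Lipschitz function on the sphere $S^{\rho-1}$, where $\rho$ is the Picard number of $X$. Its graph separates the semihomogeneous objects which lie in the aisle from the other ones. Intersection and union of $t$-structures become supremum and infimum of functions. Every $1$-Lipschitz function occurs, and it occurs for a union of intersections of Bridgeland's $t$-structures (theorem \ref{lip}). The idea of using Lipschitz graphs is taken from anti-de Sitter geometry (cf.\ \cite{Me}). Phases of semihomogeneous objects were studied by Polishchuk \cite{P1}. The closest work to this part of the paper is his recent construction of boundary $t$-structures on abelian surfaces \cite{P2}, which also uses torsion pairs in Bridgeland's hearts.

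We do not classify $t$-structures on K3 surfaces with spherical objects, and the method says nothing in dimension three and higher.

%---------------------------------------------------------------------------
\section{Intersections and rigid objects}

\subsection{Mukai's inequality}

Let $\dD$ be a triangulated category, linear over a field, with finite dimensional spaces of morphisms. A {\em $t$-structure} $\tT=(\Dlz,\Dgo)$ is a pair of strictly full subcategories, the {\em aisle} and the {\em coaisle}, such that $\Dlz[1]\subset\Dlz$, $\Dgo[-1]\subset\Dgo$, $\Hom(\Dlz,\Dgo)=0$, and every object $E$ fits in an exact triangle
$$
\tau_{\le0}E\to E\to\tau_{\ge1}E
$$
with the left term in $\Dlz$ and the right term in $\Dgo$. The aisle and the coaisle are the orthogonals of each other, so they are closed under extensions and direct summands. An object $E$ lies in $\Dlz$ iff the map $E\to\tau_{\ge1}E$ is zero, and dually.

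We use the terminology of \cite{Bo}. The $t$-structures are ordered by inclusion of aisles. The least and the greatest ones, $\mathbf 0$ and $\mathbf 1$, are called {\em trivial}. The {\em intersection} and the {\em union} of a family are its greatest lower bound and its least upper bound. The intersection is {\em naive} if its aisle is the intersection of the aisles. The union is {\em naive} if its coaisle is the intersection of the coaisles. Passing to $\dD^{op}$ exchanges aisles with coaisles and intersections with unions.

\begin{ITEM}{Definition}
A $t$-structure has {\em dimension $\le2$} if $\Hom(B,A[2])=0$ for all $A\in\Dlz$ and $B\in\Dgo$.
\end{ITEM}

This condition is self-dual. It holds for the standard $t$-structure on a smooth projective surface. It holds for {\em every} $t$-structure if $\dD$ is $2$-Calabi--Yau, that is, if $\Hom(B,A[2])\simeq\Hom(A,B)^*$ for all $A$ and $B$.

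Put $e(E)=\dim\Hom(E,E[1])$, and call $E$ {\em rigid} if $e(E)=0$. The next lemma goes back to \cite{Mu3}; see also \cite[\S2]{HMS}. We include a proof, since we need it for arbitrary objects.

\begin{LEM}\label{mukai}
For a $t$-structure of dimension $\le2$ and any object $E$,
$$
e(\tau_{\le0}E)+e(\tau_{\ge1}E)\le e(E).
$$
\end{LEM}
\begin{PROOF}
Let $A\xrightarrow{i}E\xrightarrow{p}B\xrightarrow{\delta}A[1]$ be the truncation triangle. Consider the vector space of triples
$$
\alpha\colon A\to A[1],\qquad \varepsilon\colon E\to E[1],\qquad \beta\colon B\to B[1]
$$
with $\varepsilon i=i[1]\alpha$ and $p[1]\varepsilon=\beta p$. If $\varepsilon=0$, then $\alpha$ factors through a map $A\to B$, and $\beta$ factors through a map $A[1]\to B[1]$, so both vanish. Hence this space has dimension at most $e(E)$.

On the other hand, for any $\alpha$ and $\beta$ the maps $\alpha[1]\delta$ and $\delta[1]\beta$ lie in $\Hom(B,A[2])=0$. So $(\alpha,\beta)$ extends to a morphism of triangles. Hence the space has dimension at least $e(A)+e(B)$.
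\end{PROOF}

\subsection{Existence of intersections and unions}

\begin{ITEM}{Definition}
For $t$-structures of dimension $\le2$, write $\tT_1\preceq\tT_2$ if every rigid object of $\Dlz_1$ lies in $\Dlz_2$. If also $\tT_2\preceq\tT_1$, we say that $\tT_1$ and $\tT_2$ are in the same {\em rigid class}.
\end{ITEM}

Note that $\tT_1\preceq\tT_2$ iff every rigid object of $\Dgo_2$ lies in $\Dgo_1$. Indeed, let $\tT_1\preceq\tT_2$, and let $B\in\Dgo_2$ be rigid. By lemma \ref{mukai}, $\tau^1_{\le0}B$ is rigid, so it lies in $\Dlz_2$. Its map to $B$ is therefore zero, and $B\in\Dgo_1$. The converse is dual.

\begin{PROP}\label{exist}
Let $\{\tT_i\}$ be a family of $t$-structures of dimension $\le2$. Suppose that it has a member $\tT_0$ with $\tT_0\preceq\tT_i$ for all $i$. Then the intersection of the family exists, is naive, has dimension $\le2$, and lies in the rigid class of $\tT_0$. The same holds for the union if $\tT_i\preceq\tT_0$ for all $i$.
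\end{PROP}
\begin{PROOF}
Let $\uU=\bigcap\Dlz_i$, and let $\vV$ be the smallest strictly full subcategory which contains all $\Dgo_i$ and is closed under extensions. Then $\uU[1]\subset\uU$ and $\vV[-1]\subset\vV$. Also $\Hom(\uU,\vV)=0$ and $\Hom(\vV,\uU[2])=0$, since this is so with any $\Dgo_i$ in place of $\vV$. The rigid objects of $\uU$ are those of $\Dlz_0$. It remains to construct truncation triangles.

Fix $E$, and consider the morphisms $A\to E$ with $A\in\Dlz_0$ and with cone in $\vV$. One of them is $\tau^0_{\le0}E\to E$. Choose one with $e(A)$ minimal. For any $i$ the composite
$$
\tau^0_{\le0}\tau^i_{\le0}A\to\tau^i_{\le0}A\to A\to E
$$
has its cone in $\vV$, by the octahedron axiom. Put $B=\tau^i_{\ge1}A$. Minimality and lemma \ref{mukai} give
$$
e(A)\le e(\tau^0_{\le0}\tau^i_{\le0}A)\le e(\tau^i_{\le0}A)\le e(A)-e(B).
$$
So $B$ is a rigid object of $\Dgo_i$, and hence lies in $\Dgo_0$. The map $A\to B$ is then zero, which means that $A\in\Dlz_i$. As $i$ was arbitrary, $A\in\uU$.

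The statement on unions is dual.
\end{PROOF}

As an immediate consequence we obtain

\begin{THM}\label{lattice}
Every rigid class is a complete lattice, in which the intersection and the union of any non-empty family are naive. In particular, if $\dD$ is $2$-Calabi--Yau and has no non-zero rigid objects, then all $t$-structures in $\dD$ form a complete lattice, and every intersection of aisles is an aisle.
\end{THM}

We shall see that abelian surfaces and very general cubic fourfolds give categories without rigid objects. Twisted K3 surfaces without spherical objects give further examples \cite{HMS}.

\begin{REM}\rm
In a $2$-Calabi--Yau category without rigid objects, every truncation which changes an object lowers $e$. Hence the truncation of $E$ for $\bigcap\tT_i$ is found by applying the functors $\tau^i_{\le0}$, in any order, until none of them changes the object. At most $e(E)$ steps are non-trivial.
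\end{REM}

\subsection{Semidistributivity laws}

The consistent triples of \cite{Bo} obey the modularity law. In our lattices that law fails (see remark \ref{nonmod}). They obey instead the laws known for torsion classes of modules over a finite dimensional algebra \cite{DIRRT}.

\begin{THM}\label{semidis}
Let $\tT$, $\sS$ and a non-empty family $\{\tT_i\}$ lie in one rigid class.
\begin{itemize}
\item[{\it i})] If $\tT\cap\tT_i=\sS$ for all $i$, then $\tT\cap\bigcup\tT_i=\sS$.
\item[{\it ii})] If $\tT\cup\tT_i=\sS$ for all $i$, then $\tT\cup\bigcap\tT_i=\sS$.
\end{itemize}
\end{THM}
\begin{PROOF}
By duality it suffices to prove {\it i}). Write $\sS=(\uU,\vV)$ and $\tT\cap\bigcup\tT_i=(\uU',\vV')$, so that $\vV'\subset\vV$. Suppose that the inclusion is strict, and choose $E\in\vV\setminus\vV'$ with $e(E)$ minimal. The $\uU'$-part of $E$ is non-zero. It lies in $\vV$, being an extension of $E$ by an object of $\vV'[-1]$. By lemma \ref{mukai} we may replace $E$ by this part, and so assume that $0\ne E\in\uU'\cap\vV$.

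Since $E$ lies in the aisle of $\bigcup\tT_i$, it does not lie in $\bigcap\Dgo_i$. Choose $i$ with $A=\tau^i_{\le0}E\ne0$, and put $B=\tau^i_{\ge1}E$. We have $B\in\Dgo_i\subset\vV$, hence also $A\in\vV$. The object $A$ is not rigid, because the rigid objects of $\Dlz_i$ lie in $\uU$. Thus $e(B)<e(E)$, and $B\in\vV'$ by minimality. So the map $E\to B$ is zero, and $E\in\Dlz_i$. As $E$ also lies in the aisle of $\tT$, we get $E\in\uU\cap\vV=0$, a contradiction.
\end{PROOF}

\subsection{Two examples on K3 surfaces}

From now on the ground field is $\cc$. We write $F^\vee$ for the derived dual of a complex $F$.

Let $X$ be a projective K3 or abelian surface, and let $\tT_X=(\Dlz_X,\Dgo_X)$ be the standard $t$-structure in $\dD^b(X)$. The dual $t$-structure $\tilde\tT_X$ of \cite{Bo} has coaisle $\{F: F^\vee\in\dD_X^{\le1}\}$. Denote by $I(X)$ the interval of all $t$-structures between $\tT_X[2]$ and $\tilde\tT_X$.

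\begin{LEM}\label{interval}
A $t$-structure lies in $I(X)$ iff $L[2]\in\Dlz$ and $L[1]\in\Dgo$ for all line bundles $L$. In this case the same holds for all vector bundles.
\end{LEM}
\begin{PROOF}
Membership in $I(X)$ means that $\dD_X^{\le-2}\subset\Dlz$ and $(\dD_X^{\le1})^\vee\subset\Dgo$. Since $X$ is smooth and projective, every object of $\dD_X^{\le n}$ is a direct summand of a bounded complex of sums of line bundles placed in degrees $\le n$.
\end{PROOF}

\noindent{\bf Example.} Let $X$ be a K3 surface without smooth rational curves. A non-zero rigid torsion sheaf would have $c_1^2<0$, so there is none. By lemma \ref{mukai}, applied to the tilt at torsion sheaves, a rigid sheaf is then torsion free. Hence it is locally free \cite[\S3]{Mu3}. Again by lemma \ref{mukai}, the cohomology sheaves of any rigid object are locally free. All members of $I(X)$ truncate such an object in the same way. As line bundles are rigid, lemma \ref{interval} shows that $I(X)$ is exactly one rigid class. So it is a complete lattice.

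\medskip

For the second example we need a lemma, which will serve again in section \ref{abelian}. It is a variant of the weak Cousin condition of \cite{AJS} for $t$-structures which need not be local.

\begin{LEM}\label{points}
Let $Y$ be a connected smooth projective surface, $\alpha$ a Brauer class on $Y$, and $a$, $b$ non-zero $\alpha$-twisted sheaves of finite length. No $t$-structure in $\dD^b(Y,\alpha)$ has $a\in\Dlz$ and $b[1]\in\Dgo$.
\end{LEM}
\begin{PROOF}
We take stalks in the \'etale topology, where $\alpha$ is locally trivial. Choose points $x$ and $y$ in the supports of $a$ and $b$. Let $\Gamma$ be an integral curve through both, $\eta$ its generic point, and $F$ a twisted sheaf with support $\Gamma$. Suppose that the $t$-structure exists, and let $A\to F[1]\to B$ be the truncation triangle.

If $m$ is the largest integer with $\mathcal H^m(A)_y\ne0$, then $\Hom(A,b[-m])\ne0$. But $\Hom(A,b[j])=0$ for $j\le1$. So $\mathcal H^m(A)$ vanishes at $y$, hence at $\eta$, for all $m\ge-1$. It follows that $\mathcal H^{-1}(B)_\eta=F_\eta$.

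Next, $a^\vee=a'[-2]$ for a sheaf $a'$ with the same support as $a$, and
$$
\Hom(B^\vee,a'[j-2])=\Hom(a,B[j])=0\quad\mbox{for } j\le0.
$$
As before, this gives $\mathcal H^m(B^\vee)_\eta=0$ for $m\ge2$. But a complex over a discrete valuation ring is the sum of its cohomology. So $B_\eta$ has the summand $F_\eta[1]$, with $F_\eta$ a non-zero torsion module, and therefore $\mathcal H^2(B^\vee)_\eta\ne0$. This is a contradiction.
\end{PROOF}

In Bondal's example on $\pp^2$ the intersection exists, although it is not naive. In the following one it does not exist. The configuration is modelled on the failure of the lattice property for non-crossing partitions of affine type \cite{Mc}.

\begin{THM}\label{kummer}
Let $X$ be a projective K3 surface with two disjoint smooth rational curves $C$ and $C'$, for instance a Kummer surface. There are four $t$-structures $\sS_1,\sS_2\subseteq\tT_1,\tT_2$, all images of $\tT_X$ under autoequivalences, such that no $t$-structure lies above both $\sS_i$ and below both $\tT_j$. In particular, neither $\tT_1\cap\tT_2$ nor $\sS_1\cup\sS_2$ exists.
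\end{THM}
\begin{PROOF}
For a spherical object $a$, let $\Phi_a$ be the twist of Seidel and Thomas \cite{ST}. It is an autoequivalence, $\Phi_aE$ is the cone of $\RHom(a,E)\otimes a\to E$, and $\Phi_aa=a[-1]$. Put
$$
a_1=\oO_C,\quad a_2=\oO_C(-1),\qquad b_1=\oO_{C'},\quad b_2=\oO_{C'}(-1).
$$
Let $\sS_i$ have the aisle $\Phi_{a_i}^3\Dlz_X$, and let $\tT_j$ have the aisle $\Phi_{b_j}^{-3}\dD_X^{\le3}$.

The sheaves $a=a_i$ and $b=b_j$ have disjoint supports. Hence their twists commute, and $\Phi_b\Phi_aE$ is an iterated extension of
$$
E,\qquad \RHom(a,E)\otimes a[1],\qquad \RHom(b,E)\otimes b[1].
$$
For $E\in\dD_X^{\le n}$ all three objects lie in $\dD_X^{\le n+1}$. So $\Phi_b^3\Phi_a^3\Dlz_X\subset\dD_X^{\le3}$, that is, $\sS_i\subseteq\tT_j$.

Suppose that $(\uU,\vV)$ lies in between. Then $a_i[-3]=\Phi_{a_i}^3a_i$ lies in $\uU$, and $b_j[-1]=\Phi_{b_j}^{-3}(b_j[-4])$ lies in $\vV$. For $x\in C$ and $y\in C'$, the sheaves $\oO_x$ and $\oO_y$ are the cones of maps $a_2\to a_1$ and $b_2\to b_1$. Thus $\oO_x[-3]\in\uU$ and $\oO_y[-2]\in\vV$. After a shift, this contradicts lemma \ref{points}.
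\end{PROOF}

%---------------------------------------------------------------------------
\section{Comparison with stability conditions}

\subsection{Semistable objects in aisles}

Let $\dD$ be $2$-Calabi--Yau, with $\bigoplus_i\Hom(E,F[i])$ finite dimensional for all $E$ and $F$. Denote by $N$ its numerical Grothendieck group, by $v(E)\in N$ the class of $E$, and by $\langle\ ,\ \rangle=-\chi$ the Mukai form.

Let $\sigma=(Z,\pP)$ be a stability condition \cite{Br1} with central charge $Z\colon N\to\cc$. Semistable objects are non-zero by convention, and $\f(a)$ is the phase of $a$. For every real $t$, the subcategories $\pP(>t)$ and $\pP(\ge t)$ are aisles, with hearts $\pP(t,t+1]$ and $\pP[t,t+1)$. If an aisle lies between $\uU[1]$ and $\uU$, where $\uU$ is the aisle of a bounded $t$-structure, then it is bounded too, and its heart is the {\em tilt} of the heart of $\uU$ at a torsion pair \cite{HRS}. Every torsion pair arises in this way.

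The universal cover of $GL_2^+(\rr)$ acts on stability conditions. It preserves semistable objects and changes phases by an increasing bijection of $\rr$ which commutes with $t\mapsto t+1$. We use this action to normalize $Z$.

\begin{LEM}\label{chi}
Let $a$ and $b$ be semistable, with $0<\f(b)-\f(a)<2$ and $\chi(a,b)>0$. Then $\Hom(a,b)\ne0$.
\end{LEM}
\begin{PROOF}
By semistability and Serre duality, $\Hom(a,b[i])=0$ unless $0\le\f(b)+i-\f(a)\le2$. The only even $i$ in this range is $0$.
\end{PROOF}

An aisle need not contain the Harder--Narasimhan factors of its objects. The next lemma shows that its semistable objects nevertheless control all the phases which occur.

\begin{LEM}\label{detect}
Suppose that $\dD$ has no non-zero rigid objects, and let $\tT$ be any $t$-structure. If an object of $\Dlz$ has a Harder--Narasimhan factor of phase $t$, then $\Dlz$ contains a semistable object of phase $\le t$. Dually, if an object of $\Dgo$ has a factor of phase $t$, then $\Dgo$ contains a semistable object of phase $\ge t$.
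\end{LEM}
\begin{PROOF}
Every non-zero object has a non-zero map to its factor of lowest phase. So the set $\pP(\le t)\setminus\Dgo$ is not empty. Choose $a$ in it with $e(a)$ minimal. Put $A=\tau_{\le0}a$, and let $a'$ be the factor of $A$ of lowest phase. The map $A\to a$ is non-zero, so $\f(a')\le t$. The map $A\to a'$ is non-zero, so $a'\notin\Dgo$. By minimality and lemma \ref{mukai},
$$
e(a)\le e(a')\le e(A)\le e(a).
$$
As there are no rigid objects, lemma \ref{mukai} now forces $a'\simeq A\simeq a$. Thus $a$ is semistable and lies in $\Dlz$.
\end{PROOF}

In particular, the aisle and the coaisle of a non-trivial $t$-structure both contain semistable objects.

\subsection{A very general cubic fourfold}

Let $W$ be a smooth cubic fourfold whose only integral classes of type $(2,2)$ are the multiples of the square of the hyperplane class. Let $\dD=\langle\oO,\oO(1),\oO(2)\rangle^\perp\subset\dD^b(W)$. We use the following facts. The category $\dD$ is $2$-Calabi--Yau \cite{Ku}. The lattice $N$ is the positive definite root lattice $A_2$ \cite{AT}. There is a stability condition $\sigma$ for which $Z\colon N_\rr\to\cc$ is bijective \cite{BLMS}, and each root of $N$ is the class of a $\sigma$-stable object \cite{BLMNPS}. We normalize $\sigma$ so that $\langle v,v\rangle=|Z(v)|^2$.

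\begin{THM}\label{cubic}
All $t$-structures in $\dD$ form a complete lattice. For each non-trivial one there is $\f\in\rr$ with
$$
\pP(>\f+\tfrac12)\subset\Dlz\subset\pP(\ge\f).
$$
In particular, it is bounded and is a tilt of $\pP(t,t+1]$ for $\f-\frac12\le t<\f$.
\end{THM}
\begin{PROOF}
A semistable object $a$ has $e(a)=\langle v(a),v(a)\rangle+2\dim\Hom(a,a)\ge4$. By lemma \ref{mukai}, $e(E)\ge4$ for all $E\ne0$. So theorem \ref{lattice} applies.

A stable object $c$ whose class is a root has $e(c)=4$. By lemma \ref{mukai}, it lies in $\Dlz$ or in $\Dgo$ for any $t$-structure. The phases of these objects form a coset of $\frac13\zz$. Also, by lemma \ref{chi}, $\Hom(a,b)\ne0$ for semistable $a$, $b$ with $\frac12<\f(b)-\f(a)<\frac32$.

Suppose that $a\in\Dlz$ and $b\in\Dgo$ are semistable and $\f(b)-\f(a)>\frac12$. Then $\f(b)-\f(a)\ge\frac32$. Choose $c$ as above with $\frac12<\f(c)-\f(a)<1$. Since $\Hom(a,c)\ne0$, we have $c\in\Dlz$. The pair $(c,b)$ again has a difference of phases greater than $\frac12$, and this difference has dropped by more than $\frac12$. This cannot be repeated for ever. Hence $\f(b)-\f(a)\le\frac12$ for all such pairs. Let $\f$ be the infimum of the phases of semistable objects in $\Dlz$, and apply lemma \ref{detect}.
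\end{PROOF}

%---------------------------------------------------------------------------
\section{Abelian surfaces}\label{abelian}

\subsection{Positions of semistable objects}

Let $X$ be an abelian surface of Picard number $\rho$, and $\dD=\dD^b(X)$. The lattice $N=\zz\oplus\NS(X)\oplus\zz$ has signature $(2,\rho)$. We use three known results.
\begin{itemize}
\item[(A)] For every $D\in\NS(X)_\qq$ there is a simple semihomogeneous vector bundle $V$ whose class is a positive multiple of $(1,D,D^2/2)$. It has $e(V)=2$ \cite{Mu1}.
\item[(B)] For every primitive isotropic $v\in N$ there are an abelian surface $Y$, a Brauer class $\alpha$ on it, and an equivalence $\dD\simeq\dD^b(Y,\alpha)$ which takes $\pm v$ to the class of a point. For $v$ of positive rank, $Y$ is the moduli space of stable bundles of class $v$, and the kernel is the twisted universal bundle (see \cite{Mu1}, \cite[\S4]{Y}). The case of rank zero reduces to this one by a line bundle twist and the Fourier transform of \cite{Mu2}.
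\item[(C)] The maps $Z\colon N_\rr\to\cc$ with negative definite kernel form two connected components, exchanged by complex conjugation. Bridgeland's connected space $\Stab^\dagger(X)$ of locally finite stability conditions is a covering of one of them \cite[\S15]{Br2}.
\end{itemize}

Every object $E\ne0$ has $e(E)\ge2$. We recall the well known argument. By lemma \ref{mukai} one may assume that $E$ is a sheaf. A sufficiently ample twist followed by the Fourier transform turns it into a vector bundle on the dual surface. For a vector bundle, the trace splits off $H^1(\oO)=\cc^2$ from $\Ext^1(E,E)$. Therefore, by theorem \ref{lattice}, {\em all $t$-structures in $\dD$ form a complete lattice}.

An object with $e=2$ is called {\em semirigid}. By lemma \ref{mukai}, a semirigid object lies in the aisle or in the coaisle of any $t$-structure. In particular, it is semistable for every stability condition (cf.\ \cite{HMS}).

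Fix $\sigma=(Z,\pP)\in\Stab^\dagger(X)$. The form $-\langle\ ,\ \rangle$ makes $\ker Z$ a Euclidean space $\rr^\rho$. Let $p\colon N_\rr\to\rr^\rho$ be the orthogonal projection, and let $S\subset\rr^\rho$ be the unit sphere. We normalize $\sigma$ so that
$$
\langle v,v\rangle=|Z(v)|^2-|p(v)|^2.
$$

\begin{ITEM}{Definition}
The {\em position} of a semistable object $a$ is the pair $(\f,x)$, where $\f=\f(a)$ and $x=p(v(a))/|Z(a)|$.
\end{ITEM}

The position of $a[1]$ is $(\f+1,-x)$. A semistable object of class $v$ has $\langle v,v\rangle=e(a)-2\dim\Hom(a,a)$. So a stable object has $|x|\le1$, with equality iff it is semirigid. For a semistable object, $x$ is a convex combination of the vectors of its stable factors. Thus always $|x|\le1$. The same formula shows that $x\in S$ for every semirigid object.

For $x$, $y$ in the closed unit ball, put
$$
d(x,y)=\tfrac1\pi\arccos(x\cdot y)\in[0,1].
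$$
Then $d(x,-y)=1-d(x,y)$. On $S$ this is the angular metric, scaled to have diameter $1$. For any $x$ in the ball, the function $d(x,\cdot)$ on $S$ is $1$-Lipschitz, because it is the distance to the point $(x,\sqrt{1-|x|^2})$ of the sphere whose equator is $S$.

If $a$ and $b$ have positions $(\f,x)$ and $(\psi,y)$, then
\begin{equation}\label{euler}
\chi(a,b)=|Z(a)|\,|Z(b)|\,\bigl(x\cdot y-\cos\pi(\psi-\f)\bigr).
\end{equation}
Hence lemma \ref{chi} gives
\begin{equation}\label{hom}
d(x,y)<\psi-\f<2-d(x,y)\quad\Longrightarrow\quad\Hom(a,b)\ne0.
\end{equation}

The positions of semirigid objects are dense in $\rr\times S$. Indeed, $(\rr/2\zz)\times S$ is the set of isotropic rays in $N_\rr$, and the rays of the vectors $\pm(1,D,D^2/2)$, $D\in\NS(X)_\qq$, are dense in it. So already the shifts of the bundles from (A) have dense positions.

\subsection{The function of a $t$-structure}

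\begin{LEM}\label{causal}
Let $\tT$ be a $t$-structure, $a$ a semistable object with position $(\f,x)$, and $c$ a semirigid object with position $(\psi,u)$.
\begin{itemize}
\item[{\it i})] If $a\in\Dlz$ and $\psi>\f+d(x,u)$, then $c\in\Dlz$.
\item[{\it ii})] If $a\in\Dgo$ and $\psi<\f-d(x,u)$, then $c\in\Dgo$.
\end{itemize}
\end{LEM}
\begin{PROOF}
We prove {\it i}); the proof of {\it ii}) is symmetric. If $d(x,u)=1$, then $x=-u$, and we replace $a$ by $a[1]$. So we may assume that $d(x,u)<1$. Choose numbers $\psi_1<\dots<\psi_n=\psi$ with
$$
d(x,u)<\psi_1-\f<2-d(x,u),\qquad \psi_{k+1}-\psi_k<1.
$$
Put $c_n=c$, and for $k<n$ choose a semirigid object $c_k$ with position sufficiently close to $(\psi_k,u)$. By (\ref{hom}) there are non-zero maps $a\to c_1$ and $c_k\to c_{k+1}$. A semirigid object which receives a non-zero map from $\Dlz$ is not in $\Dgo$, so it is in $\Dlz$. By induction, all $c_k$ lie in $\Dlz$.
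\end{PROOF}

\begin{ITEM}{Definition}
For $u\in S$, let $f_\tT(u)$ be the infimum of $\f+d(x,u)$ over the positions $(\f,x)$ of semistable objects in $\Dlz$.
\end{ITEM}

Thus $f_{\mathbf 0}=+\infty$ and $f_{\mathbf 1}=-\infty$.

\begin{PROP}\label{function}
Let $\tT$ be non-trivial. Then $f=f_\tT$ is finite and $1$-Lipschitz. It is the only continuous function on $S$ such that the semirigid objects positioned strictly above its graph lie in $\Dlz$, and those strictly below lie in $\Dgo$. If semistable objects $a\in\Dlz$ and $b\in\Dgo$ have positions $(\f,x)$ and $(\psi,y)$, then
\begin{equation}\label{squeeze}
\psi-d(y,u)\le f(u)\le\f+d(x,u)\qquad\mbox{for all } u\in S.
\end{equation}
\end{PROP}
\begin{PROOF}
Such objects $a$ and $b$ exist by lemma \ref{detect}. So $f$ is the infimum of a non-empty family of $1$-Lipschitz functions. It is therefore $1$-Lipschitz or identically $-\infty$. A semirigid object above the graph lies in $\Dlz$ by lemma \ref{causal}. One below the graph is not in $\Dlz$ by the definition of $f$, so it is in $\Dgo$.

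The right inequality in (\ref{squeeze}) holds by definition. If the left one failed, then by density some semirigid object would lie strictly above the graph of $f$ and strictly below that of $\psi-d(y,\cdot)$. By lemma \ref{causal} it would lie in both $\Dlz$ and $\Dgo$, which is impossible. In particular, $f$ is finite. Uniqueness also follows from density.
\end{PROOF}

\subsection{Every $t$-structure is a tilt}

\begin{THM}\label{tilt}
Let $X$ be an abelian surface, and let $(Z,\pP)$ be any point of $\Stab^\dagger(X)$. For every non-trivial $t$-structure in $\dD^b(X)$ there is $\f\in\rr$ such that
$$
\pP(>\f+1)\subset\Dlz\subset\pP(>\f)\qquad\mbox{or}\qquad
\pP(\ge\f+1)\subset\Dlz\subset\pP(\ge\f).
$$
Thus the non-trivial $t$-structures are bounded, and they are exactly the tilts of the hearts $\pP(\f,\f+1]$ and $\pP[\f,\f+1)$.
\end{THM}
\begin{PROOF}
The statement is not affected by normalizing $Z$. We shall prove:
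$$
\mbox{if $a\in\Dlz$ and $b\in\Dgo$ are semistable, then $\f(b)-\f(a)<1$.}
\leqno(*)
$$

Let $(\f,x)$ and $(\psi,y)$ be the positions of $a$ and $b$. Inequality (\ref{squeeze}) at $u$ and at $-u$ gives
\begin{equation}\label{two}
\psi-\f\le d(x,u)+d(y,u),\qquad \psi-\f\le2-d(x,u)-d(y,u).
\end{equation}
Hence $\psi-\f\le1$. Suppose that $\psi-\f=1$. Then $d(x,u)+d(y,u)=1$ for all $u\in S$, so $y=-x$. Since $\Hom(a,b)=0$, (\ref{hom}) gives $d(x,-x)=1$, that is, $|x|=1$. Thus $x$ is an extreme point of the ball. Therefore all stable factors $s$ of $a$ and of $b[-1]$ have the same position $(\f,x)$. They are semirigid, and their classes are positive multiples of one primitive isotropic vector $v$.

Apply (B) to $v$, and identify $\dD$ with $\dD^b(Y,\alpha)$. Every semirigid object is a shift of a twisted sheaf on $Y$, because it lies in the aisle or in the coaisle of each shift of the standard $t$-structure. So $s=G_s[m_s]$ for a sheaf $G_s$. This sheaf has finite length, as its class is a multiple of the class of a point.

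Let us check that $m_s$ does not depend on $s$. By density there is a semirigid object $V$ with $\langle v(V),v\rangle\ne0$. After a shift, it is a sheaf of positive rank on $Y$. Then $\Hom(V,G_s)\ne0$ and $\chi(V,G_s)>0$. The first condition and Serre duality give
$$
0\le\f-m_s-\f(V)\le2,
$$
and the second one, by (\ref{euler}), makes both inequalities strict. Moreover, $(-1)^{m_s}$ is the sign of $\chi(V,s)$, which is the same for all $s$. So all $m_s$ are equal to one integer $m$.

It follows that $a[-m]$ and $b[-m-1]$ are sheaves of finite length on $Y$. This contradicts lemma \ref{points}, applied to a shift of $\tT$, and $(*)$ is proved.

Now let $\f$ denote the infimum of the phases of semistable objects in $\Dlz$. It is finite by $(*)$. If it is not attained, then $(*)$ and lemma \ref{detect} give $\Dlz\subset\pP(>\f)$ and $\Dgo\subset\pP(\le\f+1)$. If it is attained, they give $\Dlz\subset\pP(\ge\f)$ and $\Dgo\subset\pP(<\f+1)$. Passing to left orthogonals in the inclusions of coaisles, we obtain the theorem.
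\end{PROOF}

Call a function on $S$ a {\em cone} with {\em vertex} $(\f,x)\in\rr\times S$ if it equals $\f+d(x,\cdot)$. Apart from cones, the heart in the theorem can be taken noetherian. The torsion classes in such a heart are simply the subcategories closed under quotients and extensions.

\begin{PROP}\label{noether}
Let $\tT$ be non-trivial, and suppose that $f_\tT$ is not a cone. Then $\tT$ is a tilt of $\pP(t,t+1]$ for all $t$ in some open interval. If, before normalization, $Z(N)\subset\qq+i\qq$, then one of these hearts is noetherian.
\end{PROP}
\begin{PROOF}
Let $\f$ be the infimum of the phases of semistable objects in $\Dlz$, and $\psi$ the supremum of those in $\Dgo$. We know that $\psi\le\f+1$. Suppose that equality holds. Choose semistable objects $a_n\in\Dlz$ and $b_n\in\Dgo$ whose positions converge to points $(\f,x)$ and $(\psi,y)$. Inequalities (\ref{squeeze}) and (\ref{two}) pass to the limit. They give $y=-x$ and $f_\tT=\f+d(x,\cdot)$. If $|x|<1$, then (\ref{hom}) gives $\Hom(a_n,b_n)\ne0$ for large $n$. So $|x|=1$ and $f_\tT$ is a cone, contrary to the assumption.

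Thus $\psi<\f+1$, and by lemma \ref{detect} any $t\in(\psi-1,\f)$ will do. For the original rational $Z$, choose $t$ in the corresponding interval with $\tan\pi t\in\qq$. Then $\pP(t,t+1]$ is the heart of a stability condition whose central charge takes values in $\qq+i\qq$. Such a heart is noetherian \cite[Prop.~5.0.1]{AP}.
\end{PROOF}

\subsection{The lattice of Lipschitz functions}

By {\em Bridgeland's $t$-structures} we mean those with aisle $\pP_\tau(\ge t)$ or $\pP_\tau(>t)$, for all $\tau\in\Stab^\dagger(X)$ and $t\in\rr$. Positions are still taken with respect to $\sigma$.

\begin{THM}\label{lip}
The map $\tT\mapsto f_\tT$ takes arbitrary intersections to suprema and arbitrary unions to infima. Every $1$-Lipschitz function $S\to\rr$ equals $f_\tT$ for some union $\tT$ of intersections of Bridgeland's $t$-structures.
\end{THM}
\begin{PROOF}
A semirigid object strictly above the graph of $\sup f_{\tT_i}$ lies in all the aisles $\Dlz_i$. One strictly below this graph misses one of them. Since intersections are naive, proposition \ref{function} shows that $\sup f_{\tT_i}$ is the function of $\bigcap\tT_i$. The argument for unions is dual.

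Let $c$ be a semirigid object with position $(\f,x)$. Let $\tT_c$ be the intersection of all Bridgeland's $t$-structures whose aisles contain $c$. We claim that its function is the cone $\f+d(x,\cdot)$. It is at most this cone by definition. For the opposite inequality, take a semirigid object $c'$ with position $(\psi,u)$, where $\psi<\f+d(x,u)$. We must show that $c'$ is not in the aisle of $\tT_c$. Both objects are semistable for all $\tau\in\Stab^\dagger(X)$, and
$$
\delta(\tau)=\f_\tau(c')-\f_\tau(c)
$$
is a continuous function. It suffices to find $\tau$ with $\delta(\tau)<0$.

If $\psi<\f$, take $\tau=\sigma$. Otherwise $0\le\psi-\f<d(x,u)$. By (\ref{euler}), the isotropic vectors $v=v(c)$ and $v'=v(c')$ then satisfy $\langle v,v'\rangle>0$. Their positive combinations have positive square, so no $Z_\tau$ vanishes on them. Hence $\delta$ never equals $\pm1$, and $|\delta|<1$ everywhere, as $\Stab^\dagger(X)$ is connected. The vector $v-v'$ has negative square. By (C), it lies in the kernel of some $Z_\tau$, and there $\delta(\tau)=0$. Since $v$ and $v'$ are linearly independent, a small deformation of $Z_\tau$ makes $\delta$ negative. This proves the claim.

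Finally, let $f$ be $1$-Lipschitz. By density, $f$ is the infimum of the cones whose vertices are positions of semirigid objects $c$ above its graph. So $f$ is the function of the union of the corresponding $\tT_c$.
\end{PROOF}

By the theorem, each fibre of $\tT\mapsto f_\tT$ is a non-empty interval. So every $1$-Lipschitz function has a least and a greatest $t$-structure attached to it. This applies in particular to the cones whose vertices lie over the rays $(1,\theta,\theta^2/2)$, for arbitrary real $\theta\in\NS(X)_\rr$ (compare the boundary $t$-structures of \cite{P2}).

\begin{REM}\rm
The interval $I(X)$ between $\tT_X[2]$ and the dual $t$-structure is a single fibre. It lies over the cone whose vertex $(\f,x)$ is the position of a skyscraper sheaf $\oO_q$. Indeed, let $V$ be a simple semihomogeneous bundle, for instance a line bundle. Then $\Hom(\oO_q,V[2])\ne0$ and $\chi(\oO_q,V[2])>0$. By (\ref{euler}), the position $(\psi,u)$ of $V[2]$ satisfies $d(x,u)<\psi-\f<2-d(x,u)$. Hence $V[m]$ is strictly above the cone for $m\ge2$ and strictly below it for $m\le1$. These objects have dense positions, so the assertion follows from lemma \ref{interval} and proposition \ref{function}.
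\end{REM}

\begin{REM}\label{nonmod}\rm
The lattice of $t$-structures on $X$ is not modular. In the proof of theorem \ref{lip} we found $\tau$ for which $c$ and $c'$ have the same phase $t$, while $\chi(c,c')<0$. Their stable factors give non-isomorphic simple objects $s_1$, $s_2$ of the finite length category $\pP_\tau(t)$ with a non-split extension $0\to s_2\to M\to s_1\to0$. The aisles between $\pP_\tau(>t)$ and $\pP_\tau(\ge t)$ correspond to the torsion classes in $\pP_\tau(t)$. Let $\tT_1$, $\tT_2$, $\tT_3$ be given by the classes generated by $s_1$, $s_2$, $M$ respectively. Then $\tT_1\subsetneq\tT_3$, and every non-zero object of the third class has the quotient $s_1$. Hence
$$
(\tT_1\cup\tT_2)\cap\tT_3=\tT_3,\qquad \tT_1\cup(\tT_2\cap\tT_3)=\tT_1.
$$
\end{REM}

\end{document}
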